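# A transexponential o-minimal structure, and two counterexamples on definable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb R_{\mathrm{an,exp}}$ remains o-minimal when expanded by an analytic solution of Abel's equation $L(e^x)=L(x)+1$ with $L'>0$. Hence an o-minimal structure can define a function that grows faster than every iterate of $\exp$. This answers a question of van den Dries and Miller. We then disprove the Miller–Starchenko conjecture and answer the Peterzil–Steinhorn splitting problem negatively.

## 1. Introduction

Edmundo's description of solvable definable groups [E] leaves open two problems about torsion-free abelian groups definable in an o-minimal expansion of a real closed field.

- **The Miller–Starchenko conjecture.** Every such group of dimension one is definably isomorphic to the additive group or to the positive multiplicative group of the field.
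- **The Peterzil–Steinhorn problem** [PSte]. Is every such group of dimension two a direct product of one-dimensional definable subgroups?

Our counterexample to the first requires solving a more basic problem, raised by van den Dries and Miller [DM]. Can an o-minimal expansion of the real field define a *transexponential* function, one that eventually exceeds every iterate $\exp_n$ of $\exp$?

Throughout, $L:\mathbb R\to\mathbb R$ is any real analytic function satisfying
$$L(e^x)=L(x)+1,\qquad L'>0 .$$
Kneser [Kn] constructed such a function. Its inverse $E$ satisfies $E(x+1)=e^{E(x)}$. "Definable" allows parameters.

**Theorem A.** *The structure $(\mathbb R_{\mathrm{an,exp}},L)$ is o-minimal. It defines the transexponential function $E$.*

**Theorem B.** *Let $\Phi(x)=L(x)-L(-x)$ and $x\oplus y=\Phi^{-1}(\Phi(x)+\Phi(y))$. In the o-minimal structure $(\mathbb R_{\mathrm{an,exp}},\oplus)$, the ordered group $(\mathbb R,\oplus)$ is definably isomorphic to neither $(\mathbb R,+)$ nor $(\mathbb R^{>0},\cdot)$.*

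**Theorem C.** *For positive $w,x,y$ let*
$$\beta(w)=\sum_{n\ge1}2^{-n}w^{1/\sqrt n},\qquad \alpha(x)=\beta(1+x)-\beta(1+1/x),$$
*and $C(x,y)=\alpha(xy)-\alpha(x)-\alpha(y)$. The structure $(\mathbb R,+,\cdot,C)$ is o-minimal and polynomially bounded. In it, the torsion-free abelian group $G=\mathbb R\times\mathbb R^{>0}$ with law*
$$(s,x)(t,y)=(s+t+C(x,y),\,xy)$$
*has exactly one definable subgroup of dimension one. In particular, $G$ does not split definably.*

### Previous results

All previously known o-minimal expansions of the real field are exponentially bounded. This includes $\mathbb R_{\mathrm{an,exp}}$ [DM] and the Pfaffian closures of polynomially bounded structures [LMS]. Marker and Miller [MM] suggested $E$ as a candidate. Boshernitzan [B] showed that $E$ lies in a Hardy field. Padgett [P] proved that the germs of one-variable terms in a language containing $E$, its derivatives and their inverses form a Hardy field. Fu [F] reduced Theorem A to an unproved regularity hypothesis, using the criterion of Wilkie that we also use.

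Miller and Starchenko [MS] showed that there are at most two one-dimensional groups of the kind above, up to definable isomorphism. The conjecture holds in power bounded structures (see [E]).

Splitting was known in $\mathbb R_{\mathrm{an}}$ and certain expansions of it [PSta], and over $\mathbb R$ after passing to the Pfaffian closure [E, O]. Conversano [Co] proved it for groups with an infinite definable family of automorphisms, and recorded the general statement as an open conjecture.

### Method

We embed a nonstandard real field in a Hahn field and use a formal differential $d$ whose values have coefficients in the value group. The chain rule for $d$ holds for restricted analytic functions, but fails for $\exp$ and $L$. The main new step, Lemma 4.2, locates the leading coefficients of these failures. A dimension count then bounds the number of regular solutions of systems of equations.

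The count is inspired by Wilkie's valuation inequality [W1] and by Ax's use of differential forms [A]. The passage from regular solutions to connected components follows Milnor and Khovanskii.

## 2. Conventions and quoted results

Let $\mathcal F$ be a family of everywhere defined real $C^\infty$ functions of various arities, and let $\mathbb R_{\mathcal F}$ be the real ordered field expanded by $\mathcal F$. A *term* is a composition of real polynomials and members of $\mathcal F$. A *system* $F(p;y)=0$ consists of $n$ terms in parameters $p_1,\dots,p_m$ and unknowns $y_1,\dots,y_n$. A solution is *regular* if $\det(\partial F/\partial y)\ne0$ there.

**Fact 1** (Wilkie [W2, Theorems 1.8 and 1.9]). *Suppose that for every term $f(p,y)$ the number of connected components of $\{y:f(p,y)=0\}$ is bounded independently of $p$. Then $\mathbb R_{\mathcal F}$ is o-minimal. Moreover, every definable set is obtained from zero sets of terms by finitely many unions, intersections, coordinate projections and topological closures.*

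This is the theorem of the complement, applied to the weak structure of projections of zero sets of terms.

**Fact 2** (Speissegger [S]). *Every o-minimal expansion of the real field has an o-minimal expansion, its Pfaffian closure, which defines the antiderivatives of all continuous definable functions on intervals.*

**Fact 3** (van den Dries–Macintyre–Marker [DMM, §3]; see also [Ka, §1.3]). *Let $M\models\mathrm{Th}(\mathbb R_{\mathrm{an}})$, and let $s:\Gamma\to M^{>0}$ be a homomorphic section of its natural valuation. There is an embedding $M\to\mathbb R((t^\Gamma))$, in the language of $\mathbb R_{\mathrm{an}}$, sending $s(\gamma)$ to $t^\gamma$. Restricted analytic functions act on the Hahn field by Taylor expansion.*

**Fact 4** (van den Dries–Speissegger [DS]). *There is a polynomially bounded o-minimal structure $\mathbb R_{\mathrm{an}^*}$ that defines on $[0,1]$ every function $\sum a_nx^{\rho_n}$ with $0\le\rho_1<\rho_2<\cdots$ and $\sum|a_n|R^{\rho_n}<\infty$ for some $R>1$.*

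We twice replace derivatives by differences, as follows. If $g$ is smooth and $y_0$ is a regular solution of $\operatorname{grad}g=v$, then for all small $h\neq0$ the system
$$g(y+h\mathbf e_j)-g(y)=hv_j\qquad(1\le j\le n)\tag{1}$$
has a regular solution, which tends to $y_0$ as $h\to0$. To see this, divide by $h$, extend smoothly to $h=0$, and apply the implicit function theorem.

## 3. A formal differential

Let $M$ be a sufficiently saturated elementary extension of $\mathbb R$ equipped with all its functions and relations. Let $\mathcal O$ be the ring of finite elements of $M$, and let $\operatorname{st}:\mathcal O\to\mathbb R$ be the standard part.

The additive quotient $\Gamma=M/\mathcal O$ is an ordered real vector space. Write $\bar b$ for the image of $b\in M$. The map
$$z\longmapsto[z]=\overline{\log|z|}$$
is the natural valuation with its order reversed. Choose a real subspace $P$ with $M=P\oplus\mathcal O$. Then $\bar b\mapsto e^b$, for $b\in P$, is a section.

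By Fact 3 we regard $M$ as a subfield of the field $H$ of series $\sum c_\gamma\mathfrak m^\gamma$ with real coefficients and reverse well-ordered support in $\Gamma$. Here $e^b=\mathfrak m^{\bar b}$ for $b\in P$.

Let $\Omega$ be the $H$-vector space of such series *with coefficients in $\Gamma$*. It contains $\Gamma$ as the constant series. For nonzero $w$ in $H$ or $\Omega$, let $[w]$ be its largest exponent, called its *magnitude*, and let $\operatorname{lc}(w)$ be the corresponding coefficient. Put $[0]=-\infty$ and $\operatorname{lc}(0)=0$.

We write $w\preceq w'$, $w\prec w'$, $w\asymp w'$ when $[w]\le[w']$, $[w]<[w']$, $[w]=[w']$ respectively. The symbol $o(1)$ denotes an element $\prec1$, and $a\sim b$ means $a/b=1+o(1)$.

**Lemma 3.1.**

(a) *If $w_1,\dots,w_r\in\Omega$ have linearly independent leading coefficients, then every nontrivial $H$-linear combination of them is nonzero, with leading coefficient in the real span of the $\operatorname{lc}(w_i)$.*

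(b) *If $U\subseteq\Omega$ is a finite-dimensional $H$-subspace, then $\operatorname{lc}(U)$ is a real subspace of $\Gamma$, and $\dim_{\mathbb R}\operatorname{lc}(U)=\dim_HU$.*

*Proof.* For (a), the leading terms of the summands of greatest magnitude cannot cancel.

For (b), $\operatorname{lc}(U)$ is the set of constant coefficients of the elements $w\preceq1$ of $U$, so it is a subspace. By (a), its dimension is at most $\dim U$.

For the reverse inequality, take $0\ne w\in U$ and a linear functional $\chi$ on $\Gamma$ with $\chi(\operatorname{lc}w)\ne0$. Applied coefficientwise, $\chi$ gives a nonzero $H$-linear map $U\to H$. Its kernel $U'$ has codimension one, and $\operatorname{lc}(U')\subseteq\ker\chi$ omits $\operatorname{lc}(w)$. Induction on $\dim U$ finishes the proof. ∎

Define $d:H\to\Omega$ by
$$d\Big(\sum c_\gamma\mathfrak m^\gamma\Big)=\sum(c_\gamma\gamma)\,\mathfrak m^\gamma .$$
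This is an $\mathbb R$-linear derivation, and it commutes with Hahn summation. From the definition,
$$dz/z=[z]+o(1)\quad(z\ne0),\qquad dz\prec1\quad(z\preceq1).\tag{2}$$

For a smooth function $f$ definable in $M$, its *defect* at $a$ is
$$\omega_f(a)=d(f(a))-\sum_i\partial_if(a)\,da_i .$$
Rational functions over $\mathbb R$ have zero defect. So does a real function analytic near $\operatorname{st}(a)$, when $a$ is finite: differentiate its Taylor series term by term.

Put
$$\theta(b)=db-\frac{d(e^b)}{e^b}=-e^{-b}\omega_{\exp}(b),\qquad \omega(a)=\omega_L(a).$$
If $b=b_1+b_0$ with $b_1\in P$ and $b_0\in\mathcal O$, then $\theta(b)=db_1-\bar b$. So $\theta$ is $\mathbb R$-linear and vanishes on $\mathcal O$, and we also regard it as a map on $\Gamma$. By (2) and Abel's equation,
$$\theta(b)=b\,([b]+o(1))\qquad(b\succ1),\tag{3}$$
$$\omega(e^b)=\omega(b)+L'(b)\,\theta(b)\qquad(b\in M).\tag{4}$$

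**Lemma 3.2.** *Let $a$ be a regular solution in $M$ of $F(p;y)=0$. Let $z$ be a coordinate of $a$, or the value at $(p,a)$ of a subterm of $F$. Then $dz$ is an $M$-linear combination of the $dp_j$ and the defects $\omega_f(b)$, where $f(b)$ ranges over the evaluations of members of $\mathcal F$ made in computing $F(p;a)$.*

*Proof.* By induction on terms, the defect of each subterm is a combination of these $\omega_f(b)$. Apply this to the components of $F$, use $d(F(p;a))=0$, and invert the Jacobian. This proves the claim for the $da_i$, and then for all subterms. ∎

The coefficients in this lemma are computed from partial derivatives of the functions involved. They do not depend on the derivation.

**Lemma 3.3.** *Let $g$ be a smooth function on $[-\frac12,\frac12]$, definable in $M$, with $g^{(k)}(s)\in\mathcal O$ for all $k\in\mathbb N$ and all $s\prec1$. Let $s_1,\dots,s_r\in M$ be distinct infinitesimals.*

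(a) *The polynomial of degree $<r$ interpolating $g$ at the $s_i$ has $k$-th coefficient $g^{(k)}(0)/k!+o(1)$, for $0\le k<r$.*

(b) *There is a polynomial $Q$ of degree $<r$, with coefficients $\prec1$ in $\Omega$, such that $\omega_g(s_i)=Q(s_i)$ for all $i$.*

*Proof.* By the mean value theorem, a divided difference of order $k$ at infinitesimal nodes equals $g^{(k)}(\xi)/k!$ for some $\xi\prec1$. This is $g^{(k)}(0)/k!+o(1)$. Newton's interpolation formula gives (a).

The same argument allows repeated nodes. So there is a polynomial $\sum q_kX^k$ with all $q_k\in\mathcal O$ that agrees with $g$ to first order at each $s_i$. The Leibniz rule gives $\omega_g(s_i)=\sum s_i^k\,dq_k$, and $dq_k\prec1$ by (2). Reduce $\sum X^kdq_k$ modulo the monic polynomial $\prod(X-s_i)\in\mathcal O[X]$ to obtain $Q$. ∎

## 4. The main inequality

Put $\sigma=-\log L'$. Differentiating Abel's equation gives
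$$\sigma(x)=\log x+\sigma(\log x)\qquad(x>0).\tag{5}$$

**Lemma 4.1.** *As $x\to+\infty$ in $\mathbb R$, we have $\sigma(x)/\log x\to1$, and $\sigma^{(k)}(x)=O(1/x)$ for each $k\ge1$.*

*Proof.* Let $S=\max_{1\le j\le k}|\sigma^{(j)}|$. Differentiating (5) gives a constant $K\ge1$ with
$$S(x)\le K(1+S(\log x))/x\qquad(x\ge1).$$
For $x\ge2K$ this gives $S(x)\le(1+S(\log x))/2$. By induction on the number of logarithms needed to reach $[0,2K]$, the function $S$ is bounded on $[0,\infty)$ by $\max(1,\max_{[0,2K]}S)$. Hence $S(x)=O(1/x)$. Finally, $x\sigma'(x)=1+\sigma'(\log x)\to1$. ∎

Write $\ell_n$ for the $n$-th iterate of $\log$. Let $a\in M$ be positive infinite. Then $\sigma(a)\sim\ell_1a$. If $a'\sim a$, then $\sigma(a')-\sigma(a)\prec1$, and $\ell_na'-\ell_na\prec1$ for $n\ge1$. So the real vector space
$$\Lambda(a)=\operatorname{span}\{\overline{\sigma(\ell_na)}:n\ge0\}\subseteq\Gamma$$
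is unchanged when $a$ is replaced by $a'\sim a$.

By (5), its first $N+1$ generators span the same space as $\overline{\ell_1a},\dots,\overline{\ell_Na},\overline{\sigma(\ell_Na)}$. Comparing magnitudes gives
$$\Lambda(a)=\mathbb R\,\overline{\ell_1a}\oplus\cdots\oplus\mathbb R\,\overline{\ell_Na}\oplus\Lambda(\ell_Na).\tag{6}$$

Say that positive infinite $a,b$ lie in the same *class* if $\ell_ja\sim\ell_kb$ for some $j,k\in\mathbb N$. This is an equivalence relation, and it implies $L(a)-L(b)\in\mathcal O$.

Every nonzero element of $\Lambda(a)$ is $\bar z$ for some $z\asymp\ell_na$ with $n\ge1$. Also, $\ell_ja\asymp\ell_kb$ implies $\ell_{j+1}a\sim\ell_{k+1}b$. Therefore spaces $\Lambda(a)$ taken from distinct classes have direct sum.

**Lemma 4.2 (key lemma).** *Let $a=a_1,a_2,\dots,a_r$ be distinct positive infinite elements with $a_i\sim a$. Let $T$ be the $H$-span of $\theta(\sigma(a))$ and the differences $\omega(a_i)-\omega(a)$. Then $\operatorname{lc}(T)\subseteq\Lambda(\log a)$.*

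*Proof.* An element of $T$ has the form
$$w=c\,\theta(\sigma(a))+\sum_ic_i\,\omega(a_i),\qquad c,c_i\in H,\quad\sum_ic_i=0 .$$
Put
$$b_n=\ell_na,\qquad\kappa_n=1/L'(b_{n+1}),\qquad u_i=L(a_i)-L(a),\qquad m_k=\sum_ic_iu_i^k .$$
Thus $m_0=0$ and $[\kappa_n]=\overline{\sigma(b_{n+1})}$.

For $n\ge1$ we have $\theta(\ell_na_i)=\theta(b_n)$. Iterating (4) and (5) therefore gives, for every $N\ge1$,
$$w=\sum_{n=1}^ND_n\frac{\theta(b_n)}{b_n}+c\,\theta(\sigma(b_N))+\sum_ic_i\,\omega(\ell_Na_i),\tag{7}$$
where $D_n=cb_n+b_n\sum_ic_iL'(\ell_na_i)$. We estimate $D_N$ and the last sum in (7).

*Rescaling.* Consider the function
$$y\longmapsto\kappa_N\big(L(b_{N+1}+y)-L(b_{N+1})\big).$$
It vanishes at $0$ and has derivative $\exp(\sigma(b_{N+1})-\sigma(b_{N+1}+y))$. By Lemma 4.1, on $[-2,2]$ it is infinitely close to the identity, together with its derivatives of every finite order. The same then holds for its inverse $\phi$ on $[-1,1]$.

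By Abel's equation, the function sends the infinitesimal $\ell_{N+1}a_i-b_{N+1}$ to $s_i:=\kappa_Nu_i$. So the $s_i$ are distinct infinitesimals, and
$$\ell_Na_i=b_Ne^{\phi(s_i)},\qquad L(\ell_Na_i)=L(b_N)+\frac{s_i}{\kappa_N},\qquad(\ell_Na_i)\,L'(\ell_Na_i)=\frac1{\kappa_N\phi'(s_i)}.\tag{8}$$
The last identity uses $xL'(x)=L'(\log x)$.

*The coefficient $D_N$.* By (8), $b_NL'(\ell_Na_i)=g(s_i)/\kappa_N$, where $g=e^{-\phi}/\phi'$. The function $g$ is infinitely close to $e^{-s}$, with all derivatives. Lemma 3.3(a) and $m_0=0$ give
$$D_N=cb_N+\sum_{k=1}^{r-1}\Big(\frac{(-1)^k}{k!}+o(1)\Big)m_k\kappa_N^{k-1}.\tag{9}$$

*The remainder.* Substituting (8) in the definition of $\omega$ gives
$$\kappa_N\,\omega(\ell_Na_i)=\kappa_N\,d(L(b_N))-s_i\frac{d\kappa_N}{\kappa_N}-\frac1{\phi'(s_i)}\Big(\frac{db_N}{b_N}+\omega_\phi(s_i)\Big).$$
Apply Lemma 3.3(a) to $1/\phi'$ and Lemma 3.3(b) to $\phi$. Use (2), and reduce the resulting polynomial modulo $\prod(X-s_i)$. The right side becomes
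$$w_0-s_i[\kappa_N]+Q(s_i),$$
where $w_0\in\Omega$ is independent of $i$, and $Q$ has degree $<r$ and coefficients $\prec1$. Multiply by $c_i/\kappa_N$ and sum. The constant terms cancel, so
$$\sum_ic_i\,\omega(\ell_Na_i)=-m_1[\kappa_N]+\sum_{k=1}^{r-1}m_k\kappa_N^{k-1}\,o(1).\tag{10}$$

*Choice of $N$.* Consider the quantities $cb_N$ and $m_k\kappa_N^{k-1}$, for $1\le k<r$. The elements $c$ and $m_k$ do not depend on $N$. An equality of magnitudes between two nonzero quantities therefore prescribes the value of $[\kappa_N]$, or of $[b_N]-(k-1)[\kappa_N]$.

These vectors are the images in $\Gamma$ of elements $\sim b_{N+2}$ and $\sim b_{N+1}$ respectively. So each such equality holds for at most one $N$. Choose $N$ for which none holds.

Then there is no cancellation in (9), and each of the quantities is $\preceq D_N$. Also $\theta(\sigma(b_N))\prec b_N$ by (3). Combining (3), (7) and (10), and absorbing the errors into the term $n=N$, we get
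$$w=\sum_{n=1}^ND_n\big(\overline{b_{n+1}}+o(1)\big)-m_1\,\overline{\sigma(b_{N+1})}.$$
The vectors $\overline{b_2},\dots,\overline{b_{N+1}},\overline{\sigma(b_{N+1})}$ are linearly independent and lie in $\Lambda(b_1)$. By Lemma 3.1(a), $\operatorname{lc}(w)\in\Lambda(b_1)$. ∎

For a finite set $A\subseteq M$, let $A^+$ be its set of positive infinite elements. Define:

- $\lambda(A)$, the number of classes meeting $A^+$;
- $W(A)$, the $H$-span of all $\theta(a)$ with $a\in A$ and all $\omega(a)-\omega(b)$ with $a,b\in A^+$ in the same class;
- $\delta(A)$, the dimension of the span of $\{da:a\in A\}$ in $\Omega/W(A)$;
- $V(A)=\operatorname{span}_{\mathbb R}\{\bar a:a\in A\}+\sum_{a\in A^+}\Lambda(a)$.

**Proposition 4.3.**

(a) $\lambda(A)\le\delta(A)$.

(b) *The vectors $[z]$, for nonzero $z\in\operatorname{span}_{\mathbb R}A$, span a space of dimension at most $\delta(A)$ modulo $V(A)$.*

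*Proof.* Number the classes meeting $A^+$ by $\nu=1,\dots,\lambda$. Choose integers $n(a)\ge0$, for $a\in A^+$, so that the elements $\ell_{n(a)}a$ coming from any one class are pairwise related by $\sim$. Let $b_\nu$ be one of these elements for class $\nu$.

Let $B\subseteq\Gamma$ be spanned by all $\bar a$ with $a\in A$, and all $\overline{\ell_ja}$ with $a\in A^+$ and $j\le n(a)$. Put $\Lambda=\bigoplus_\nu\Lambda(b_\nu)$, and write $B=B_0\oplus(B\cap\Lambda)$. Since $B$ is finite-dimensional, there is $N$ with
$$B\cap\Lambda\subseteq\sum_\nu\operatorname{span}\{\overline{\ell_1b_\nu},\dots,\overline{\ell_Nb_\nu},\overline{\sigma(\ell_Nb_\nu)}\}.$$

Let $T_\nu$ be the space of Lemma 4.2 for the set of points $\ell_{n(a)+N}\,a$ coming from class $\nu$, with base point $\ell_Nb_\nu$. Put
$$B_1=B_0\oplus\bigoplus_\nu\bigoplus_{j=1}^N\mathbb R\,\overline{\ell_jb_\nu},\qquad W'=\operatorname{span}_H\theta(B_1)+\sum_\nu T_\nu,\qquad U=W'+\sum_{a\in A}H\,da .$$

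Since $\theta(\sigma(\ell_Nb_\nu))\in T_\nu$, we have $\theta(B)\subseteq W'$. For $a$ in class $\nu$ and $j\ge1$, we have $\overline{\ell_{n(a)+j}\,a}=\overline{\ell_jb_\nu}$. Hence $\theta(\ell_ja)\in W'$ for all $a\in A^+$ and $j\le n(a)+N$.

By (4), it follows that $\omega(a)\equiv\omega(\ell_{n(a)+N}\,a)$ modulo $W'$. Thus $W(A)\subseteq W'$, and
$$\dim U\le\delta(A)+\dim B_1+\sum_\nu\dim T_\nu.\tag{11}$$

We now exhibit leading coefficients of $U$. The identity $d(\log z)=\theta(\log z)+dz/z$ shows inductively that $d(\ell_ja)\in U$ for $a\in A^+$ and $j\le n(a)+N$. By (2):

- if $z\ne0$ and $dz\in U$, then $[z]\in\operatorname{lc}(U)$;
- if $dz$ and $\theta(z)$ lie in $U$, then so does $d(e^z)/e^z$, and hence $\bar z\in\operatorname{lc}(U)$.

So $\operatorname{lc}(U)$ contains $B$ and all $\overline{\ell_jb_\nu}$ with $1\le j\le N+1$. It therefore contains
$$S=B_1\oplus\bigoplus_\nu\Big(\mathbb R\,\overline{\ell_{N+1}b_\nu}\oplus\operatorname{lc}(T_\nu)\Big).$$
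This sum is direct by (6), because $B_0\cap\Lambda=0$ and Lemma 4.2 gives $\operatorname{lc}(T_\nu)\subseteq\Lambda(\ell_{N+1}b_\nu)$.

By Lemma 3.1(b), $\dim S=\dim B_1+\lambda+\sum\dim T_\nu$ and $\dim\operatorname{lc}(U)=\dim U$. With (11), this gives
$$\lambda+\dim\big(\operatorname{lc}(U)/S\big)\le\delta(A).$$
This proves (a). It also proves (b), since $S\subseteq V(A)$ and $[z]\in\operatorname{lc}(U)$ for every nonzero $z\in\operatorname{span}_{\mathbb R}A$. ∎

## 5. Proof of Theorem A

Let $q(x)=1/(1+x^2)$. Let $\mathcal F_0$ consist of:

- the function $\exp$;
- all functions $f(q(x_1),\dots,q(x_n))$ with $f$ analytic near $[0,1]^n$;
- the function $\Delta(x,y)=L(x^2+q(y))-L(x^2)$.

Functions of the second kind have zero defect everywhere. The defect of $\Delta$ is $\omega(x^2+q(y))-\omega(x^2)$. It vanishes if $x$ is finite. If $x$ is infinite, its two arguments lie in the same class.

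The *value set* of a solution $a$ of $F(p;y)=0$ consists of the coordinates of $p$ and $a$, the values of all subterms, and the two arguments of $L$ in each evaluation of $\Delta$. Call a finite set $A$ *controlled by $p$* if
$$dz\in W(A)+\sum_{j=1}^mH\,dp_j\qquad\text{for all }z\in A .$$
In that case $\delta(A)\le m$.

By Lemma 3.2, the value set of a regular solution of an $\mathcal F_0$-system is controlled by $p$. Being controlled by $p$ is preserved by finite unions, and by adjoining the logarithm of a positive element.

**Proposition 5.1.** *For every $\mathcal F_0$-system, the number of regular real solutions is finite and bounded independently of $p\in\mathbb R^m$.*

*Proof.* Suppose not. By saturation and Ramsey's theorem, there are $p\in M^m$ and a sequence $(a^i)_{i\in[0,1]}$ of distinct regular solutions that is indiscernible over $p$. Extend each $a^i$, in the same way, to a tuple listing its value set. The sequence remains indiscernible. Relations such as $\prec$, $\sim$ and membership in $\mathcal O$ depend only on types, so indiscernibility applies to them.

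*Step 1: few magnitudes occur.* Let $(z_i)$ be a positive infinite coordinate of the sequence. By Proposition 4.3(a), it meets at most $m$ classes. So there are $k,k'$ such that $\ell_kz_i\sim\ell_{k'}z_j$ for some, and hence all, $i<j$. Using three indices gives $\ell_kz_j\sim\ell_{k'}z_j$, so $k=k'$.

Fix one $k$ that works for all such coordinates, and adjoin $\ell_1z_i,\dots,\ell_kz_i$ to each tuple $a^i$. The spaces $\Lambda(\ell_kz_i)$ do not depend on $i$. Their sum $\Lambda_0$ has countable dimension.

Let $B\subseteq\Gamma$ be spanned by the images of all coordinates of all the $a^i$. If $A$ is the set of coordinates of finitely many $a^i$, then $\delta(A)\le m$, and $V(A)\subseteq B+\Lambda_0$ by (6). Proposition 4.3(b) now gives:

$(*)$ The vectors $[z]$, for nonzero real linear combinations $z$ of coordinates of the $a^i$, span a space of at most countable dimension modulo $B$.

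*Step 2: taking a logarithm.* Let $\psi$ be a real linear form such that $b_i=\psi(a^i)$ is nonconstant, and hence strictly monotone. For $i<j<l$, the number
$$\rho=\operatorname{st}\frac{b_j-b_i}{b_l-b_i}$$
does not depend on the indices. Using four indices gives $\rho^2=\rho$.

For $0<i<1$, put $h_i=|b_i-b_0|$ if $\rho=0$, and $h_i=|b_i-b_1|$ if $\rho=1$. In either case the $h_i$ have pairwise distinct magnitudes.

There are uncountably many $i$. So $(*)$ yields a relation
$$\sum_ir_i\log h_i-\sum_i\psi_i(a^i)\in\mathcal O,$$
with finite sums, real numbers $r_i$, real linear forms $\psi_i$, and $r_{i_0}=1$ for some $i_0\in(0,1)$. Move $i_0$ slightly, keeping all other indices fixed. By indiscernibility the relation persists. Subtract the two relations and use indiscernibility again. With $\psi'=\psi_{i_0}$, we obtain
$$\psi'(a^i-a^j)-\log(h_i/h_j)\in\mathcal O\qquad(0<i<j<1).\tag{12}$$

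*Step 3: descent.* Fix $0<i<j<1$ and put $v=a^i-a^j\neq0$. Whenever $\psi(v)\ne0$, the form $\psi'$ in (12) has $\psi'(v)\succ1$.

Suppose that $\psi(v)\succ1$. Then $h_i,h_j\succ1$ by indiscernibility, and $\psi(v)\asymp\max(h_i,h_j)$. So (12) gives
$$1\prec\psi'(v)\prec\psi(v).$$
Iterating, we find infinitely many magnitudes in the real span of the coordinates of $v$. That span is finite-dimensional, a contradiction. ∎

**Proposition 5.2.** *$\mathbb R_{\mathcal F_0}$ is o-minimal.*

*Proof.* We verify the hypothesis of Fact 1. Let $z_1,\dots,z_k$ lie in distinct components of $Z=\{y:f(p,y)=0\}$. Choose $R>\max|z_i|$, and put $g(y)=f(p,y)^2+\varepsilon|y|^2$.

As $\varepsilon\downarrow0$, the compact sets $\{g\le\varepsilon R^2\}$ decrease to $Z\cap\{|y|\le R\}$. A nested intersection of compact connected sets is connected. So for small $\varepsilon$ the $z_i$ lie in distinct components of $\{g\le\varepsilon R^2\}$, and hence of the bounded open set $\{g<\varepsilon R^2\}$.

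On the boundary of each of these open components, $g=\varepsilon R^2$. For all small vectors $v$, the function $g(y)-v\cdot y$ therefore has a local minimum in each of them. By Sard's theorem, we may take $v$ to be a regular value of $\operatorname{grad}g$.

For small $h\ne0$, system (1) then has at least $k$ regular solutions. It is a fixed $\mathcal F_0$-system with parameters $(p,\varepsilon,v,h)$. Proposition 5.1 bounds $k$ independently of $p$. ∎

The structure $\mathbb R_{\mathcal F_0}$ defines $\exp$ and all restricted analytic functions. It also defines $L'$ on $(0,\infty)$, as a limit of difference quotients given by $\Delta$. By Fact 2, its Pfaffian closure defines $L$ on $(0,\infty)$, and then on $\mathbb R$ because $L(x)=L(e^x)-1$. Thus $(\mathbb R_{\mathrm{an,exp}},L)$ is a reduct of an o-minimal structure, so it is o-minimal.

Since $L'\to0$, we have $E(x)\ge2x$ for large $x$. Hence, for each $n$,
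$$E(x)=\exp_n(E(x-n))>\exp_n(x)$$
for all large $x$. This proves Theorem A. ∎

## 6. Approximating definable functions by regular solutions

For Theorems B and C we must show that certain functions are not definable. The next lemma serves in place of model completeness. It is in the spirit of the approximation arguments in [W2] and [LMS].

A statement holds *for rapid $t=(t_1,\dots,t_k)$* if it holds for all sufficiently large $t_1$, then all sufficiently large $t_2$ depending on $t_1$, and so on. This quantifier is first-order and respects finite conjunctions.

**Lemma 6.1.** *Suppose $\mathbb R_{\mathcal F}$ is o-minimal, and let $f:\mathbb R\to\mathbb R$ be continuous and definable in it. There is a system $F(x,t;y)=0$ which, for every $x$ and for rapid $t$, has a regular solution with $|y_1-f(x)|<1$.*

*Proof.* Call projections of zero sets of terms *existential*. They include the semialgebraic sets, and are closed under finite unions, finite intersections, products and projections.

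Two subsets of $\mathbb R^n$ are *$\eta$-close* if each point of either set with norm at most $1/\eta$ is at distance less than $\eta$ from the other set. A closed set $X$ is *approximable* if there is an existential family $(Y_t)$ such that, for every $\eta>0$, the set $Y_t$ is $\eta$-close to $X$ for rapid $t$.

*Step 1: closed definable sets are approximable.* Zero sets of terms are approximable. Approximability is preserved by finite unions, products with $\mathbb R$, and permutations of coordinates.

Suppose $Y_t,Y'_t$ approximate $X,X'$, and let $\pi$ be a coordinate projection. With a new *first* parameter $t_0$, the families
$$\{y\in Y_t:\exists y'\in Y'_t\ \ t_0|y-y'|<1\}\qquad\text{and}\qquad\pi\{y\in Y_t:|y|\le t_0\}$$
approximate $X\cap X'$ and $\operatorname{cl}(\pi X)$ respectively. Indeed, fix $\eta$. By compactness, the following hold for all large $t_0$, for points of norm at most $1/\eta$:

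- a point within $2/t_0$ of both $X$ and $X'$ is within $\eta/2$ of $X\cap X'$;
- a point of $\operatorname{cl}(\pi X)$ is within $\eta/2$ of $\pi\{y\in X:|y|\le t_0-1\}$.

Given $t_0$, it then suffices that $Y_t,Y'_t$ be $\eta'$-close to $X,X'$ for a small enough $\eta'$. This holds for rapid $t$.

Consequently the projections of approximable sets are closed under finite unions, finite intersections, projections and closure. O-minimality gives the hypothesis of Fact 1, so every definable set is such a projection. A closed definable set equals its closure, so it is approximable.

*Step 2: a minimization problem.* Let
$$Y_t=\{(u,v):\exists z\ g(t,u,v,z)=0\},\qquad t=(t_1,\dots,t_k),$$
approximate the graph of $f$. Fix $x$, and put
$$J=v^2+t_0(u-x)^2,\qquad S=\{(u,v):|v-f(x)|\ge1\}.$$
By continuity of $f$, for large $t_0$ the compact set $S\cap\{J\le f(x)^2+2\}$ misses the graph. For rapid $t$ it also misses $Y_t$, while $Y_t$ contains a point with $J<f(x)^2+1$.

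In the variables $y=(v,u,z)\in\mathbb R^n$, define
$$\Psi=J+|z|^2/t_{k+1}+t_{k+2}\,g^2 .$$
For large $t_{k+1}$, some zero of $g$ has $\Psi<f(x)^2+1$. The function $g$ has no zero on the compact set where $(u,v)\in S$ and $J+|z|^2/t_{k+1}\le f(x)^2+2$. So for large $t_{k+2}$, we have $\Psi>f(x)^2+2$ whenever $(u,v)\in S$.

The function $\Psi$ grows at least quadratically. Hence for all small $\zeta\in\mathbb R^n$, the function $\Psi-\zeta\cdot y$ attains its minimum at a point with $|v-f(x)|<1$.

The critical values of $\operatorname{grad}\Psi$ form a definable null set, which therefore has dimension less than $n$. Over all but finitely many first coordinates, its fibres have dimension less than $n-1$. By induction, the vector $\zeta=(1/t_{k+3},\dots,1/t_{k+n+2})$ avoids this set for rapid values of the new parameters. The minimum is then a regular solution of $\operatorname{grad}\Psi=\zeta$.

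Finally, pass to system (1) with $h=1/t_{k+n+3}$. Replace each reciprocal $1/t_j$ by a new unknown $y'$ with equation $t_jy'=1$. This preserves regularity and gives a system of terms. ∎

By transfer, the lemma holds in $M$. There we may choose any $x$, and then choose $t_1,t_2,\dots$ successively as large as we wish.

## 7. Proof of Theorem B

The function $L$ is bounded on $(-\infty,0]$ and tends to $+\infty$ at $+\infty$. So $\Phi$ is an odd, increasing, analytic diffeomorphism of $\mathbb R$. Let $\mathcal F_1=\mathcal F_0\cup\{\oplus\}$. By Theorem A, $\mathbb R_{\mathcal F_1}$ is o-minimal.

A definable isomorphism $(\mathbb R,\oplus)\to(\mathbb R,+)$ is continuous, so it is a nonzero multiple of $\Phi$. An isomorphism onto $(\mathbb R^{>0},\cdot)$ can be composed with $\log$. It therefore suffices to show that $\Phi$ is not definable in $\mathbb R_{\mathcal F_1}$.

Suppose it is. Apply Lemma 6.1 in $M$, with $x$ positive infinite and $t_1,\dots,t_k$ successively large. We obtain a regular solution $y$ with $|y_1-\Phi(x)|<1$. Since $\Phi(u)/u\to0$ as $u\to+\infty$, we can arrange that
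$$1\prec\Phi(y_1)\prec\Phi(x)\prec\Phi(t_1)\prec\cdots\prec\Phi(t_k).\tag{13}$$

Let $A$ consist of the elements of the value set and their negatives. Let $a_1,\dots,a_\lambda\in A^+$ represent its classes. Define $\mathbf v:A\to\mathbb R^\lambda$ by $\mathbf v(a)=0$ if $a$ is finite, and $\mathbf v(a)=\pm\mathbf e_\nu$ if $\pm a$ is in the class of $a_\nu$. Define real linear maps
$$\pi:\mathbb R^\lambda\to\Gamma,\quad\mathbf e_\nu\mapsto\overline{L(a_\nu)},\qquad\qquad\tau:\mathbb R^\lambda\to\Omega,\quad\mathbf e_\nu\mapsto\omega(a_\nu).$$

Since $L$ is constant modulo $\mathcal O$ on each class, $\overline{\Phi(a)}=\pi\mathbf v(a)$ for all $a\in A$. By (13), $\operatorname{rank}\pi\ge k+2$.

We have $\omega_\Phi(a)=\omega(a)-\omega(-a)$. For $a>0$ we have $\omega(e^{-a})=0$, so (4) gives $\omega(-a)=L'(-a)\theta(a)$. Hence
$$\omega_\Phi(a)\equiv\tau\mathbf v(a)\pmod{W(A)}\qquad(a\in A).$$

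Suppose $c=a\oplus b$ is evaluated in the system. Applying $d$ to $\Phi(c)=\Phi(a)+\Phi(b)$ gives
$$\Phi'(c)\,\omega_\oplus(a,b)=\omega_\Phi(a)+\omega_\Phi(b)-\omega_\Phi(c).$$
Also $\mathbf v(a)+\mathbf v(b)-\mathbf v(c)\in\ker\pi$. So all the defects in Lemma 3.2 lie in $W(A)+\operatorname{span}_H\tau(\ker\pi)$.

The system has $k+1$ parameters. Proposition 4.3(a) therefore gives
$$\lambda\le\delta(A)\le k+1+\dim\ker\pi .$$
Thus $\operatorname{rank}\pi\le k+1$, a contradiction. ∎

## 8. Proof of Theorem C

Put $r_n=1/\sqrt n$. The function $\beta$ is analytic on $(0,\infty)$. For $w\ge1$ we have $\beta(w)=w\sum2^{-n}(1/w)^{1-r_n}$. By Fact 4, $\alpha$ and $C$ are definable in $\mathbb R_{\mathrm{an}^*}$. So $(\mathbb R,+,\cdot,C)$ is o-minimal and polynomially bounded.

The map $(s,x)\mapsto(s-\alpha(x),\log x)$ is a Lie group isomorphism $G\to\mathbb R^2$. Definable subgroups are closed and have finitely many components, so they correspond to linear subspaces. A one-dimensional definable subgroup other than $\mathbb R\times\{1\}$ would therefore define $\alpha+c\log$ for some real $c$. As $\log$ is not definable in $\mathbb R_{\mathrm{an}^*}$, we would have $c=0$.

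It remains to prove that $\alpha$ is not definable in $(\mathbb R,+,\cdot,C)$. Suppose it is.

*Step 1: other derivations.* For a $\mathbb Q$-linear map $\chi:\Gamma\to\mathbb R$, define a derivation of $H$ by
$$D_\chi\Big(\sum c_\gamma\mathfrak m^\gamma\Big)=\sum\chi(\gamma)c_\gamma\mathfrak m^\gamma .$$
Write $\omega^\chi_f$ for its defects. We have $D_\chi z\preceq z$. The analytic chain rule and Lemmas 3.2 and 3.3 hold for $D_\chi$, with the same proofs and with $H$ in place of $\Omega$.

Since $P$ is a real subspace, $(\mathfrak m^\gamma)^r=\mathfrak m^{r\gamma}$ for real $r$. Write $w>0$ as a monomial times an element $\asymp1$. We find that the defect of $w\mapsto w^r$ is
$$\big(\chi(r[w])-r\chi([w])\big)\,w^r.\tag{14}$$

*Step 2: a linear relation.* Let $\xi(x)=x+\sqrt{1+x^2}$. This is a semialgebraic analytic diffeomorphism $\mathbb R\to\mathbb R^{>0}$. It has zero defect, because $\xi^2-2x\xi=1$.

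Apply Lemma 6.1 to $\mathcal F=\{C(\xi(x),\xi(y))\}$ and $f=\alpha\circ\xi$. In $M$, choose $X=\xi(x)$ and all the $t_j$ to be infinite monomials $\mathfrak m^\gamma$. We get a regular solution $y$ such that $z=y_1-\alpha(X)$ is finite.

If $\chi$ vanishes on $[X]$ and on all $[t_j]$, then $D_\chi$ kills $X$, $x$ and the $t_j$. By Lemma 3.2, $D_\chi z$ then equals $-\omega^\chi_\alpha(X)$ plus a fixed $M$-linear combination of expressions
$$\omega_\alpha^\chi(uv)-\omega^\chi_\alpha(u)-\omega^\chi_\alpha(v).$$
Each such expression vanishes if $\omega_\alpha^\chi(\cdot)$ is replaced by $\psi([\cdot])$, for any additive $\psi:\Gamma\to\mathbb R$.

Both $\omega^\chi_\alpha(u)$ and $\psi([u])$ change sign under $u\mapsto1/u$, and both vanish for $u\asymp1$. For $u\succ1$ we have $\omega^\chi_\alpha(u)=\omega^\chi_\beta(1+u)$ and $[u]=[1+u]$.

Collecting terms, we obtain distinct positive infinite $w_i$ and coefficients $c_i\in M$, all independent of $\chi$ and $\psi$, such that
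$$D_\chi z=\sum_ic_i\,\omega^\chi_\beta(w_i),\qquad\sum_ic_i\,\psi([w_i])=-\psi([X]).\tag{15}$$

*Step 3: isolating one exponent.* Let $\Gamma_0$ be the $\mathbb Q$-span of $[X]$, the $[t_j]$ and the $[w_i]$. Fix an additive $\psi$ that is injective on $\Gamma_0$. We claim that for infinitely many $N$,
$$r_N\Gamma_0\cap(\Gamma_0+r_1\Gamma_0+\dots+r_{N-1}\Gamma_0)=0 .$$

In a real basis of $\operatorname{span}_{\mathbb R}\Gamma_0$, all coordinates of elements of $\Gamma_0$ lie in one finitely generated field $K$. Failure at $N$ implies $r_N\in K(r_1,\dots,r_{N-1})$. Failure at all large $N$ would put every $\sqrt n$ in one finitely generated field. That is impossible, since the algebraic numbers in such a field form a finite extension of $\mathbb Q$.

For such an $N$, choose $\chi$ to vanish on $\Gamma_0+\sum_{n<N}r_n\Gamma_0$, with $\chi(r_N\gamma)=\psi(\gamma)$ for $\gamma\in\Gamma_0$. Put $\beta_N(w)=\sum_{n>N}2^{-n}w^{r_n}$. By (14),
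$$\omega^\chi_\beta(w_i)=2^{-N}\psi([w_i])\,w_i^{r_N}+\omega^\chi_{\beta_N}(w_i).\tag{16}$$

*Step 4: no cancellation.* Group the $w_i$ by their leading terms. In each group write $w_i=\rho\,\mathfrak m^\gamma(1+s_i)$, where $\rho>0$ is real, $\gamma>0$ and $s_i\prec1$. For $k$ less than the size of the group, put $m_{\gamma\rho k}=\sum c_is_i^k$, summed over the group. Let $\mu_\gamma=\max_{\rho,k}|m_{\gamma\rho k}|$.

If $\mu_\gamma=0$, all the corresponding $c_i$ vanish by Vandermonde's determinant, and we discard them. Otherwise Lemma 3.3(a), applied to $(1+s)^r$, gives for real $r$
$$\sum_{[w_i]=\gamma}c_iw_i^r=\mu_\gamma\mathfrak m^{r\gamma}\big(h_\gamma(r)+o(1)\big),\qquad h_\gamma(r)=\sum_{\rho,k}\operatorname{st}\Big(\frac{m_{\gamma\rho k}}{\mu_\gamma}\Big)\binom rk\rho^r .$$
Here $h_\gamma$ is a nonzero real exponential polynomial, independent of $N$. It has finitely many real zeros.

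For the remainder in (16), put $r'=r_{N+1}$ and
$$g(s)=\mathfrak m^{-r'\gamma}\beta_N\big(\rho\,\mathfrak m^\gamma(1+s)\big).$$
For each $k$ we have $w^k\beta_N^{(k)}(w)=O(w^{r'})$ on $[1,\infty)$, so Lemma 3.3 applies to $g$. Since $\chi(\gamma)=0$,
$$\omega^\chi_{\beta_N}(w_i)=\mathfrak m^{r'\gamma}\big(\chi(r'\gamma)\,g(s_i)+\omega^\chi_g(s_i)\big).$$
On each group, the bracket is a polynomial in $s_i$ with coefficients $\preceq1$ and degree less than the size of the group. The remainders with $[w_i]=\gamma$ therefore contribute an amount $\preceq\mu_\gamma\mathfrak m^{r'\gamma}\prec\mu_\gamma\mathfrak m^{r_N\gamma}$ to (15). Hence
$$D_\chi z=2^{-N}\sum_\gamma\psi(\gamma)\,\mu_\gamma\,\mathfrak m^{r_N\gamma}\big(h_\gamma(r_N)+o(1)\big).$$

For all but finitely many $N$, every $h_\gamma(r_N)$ is nonzero and the magnitudes $[\mu_\gamma]+r_N\gamma$ are pairwise distinct. Choose such an $N$ that is also as in Step 3. Then for every $\gamma$,
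$$\mu_\gamma\prec\mu_\gamma\mathfrak m^{r_N\gamma}\preceq D_\chi z\preceq z\preceq1 .$$
It follows that $\sum_ic_i\psi([w_i])=\sum_{\gamma,\rho}\psi(\gamma)m_{\gamma\rho0}$ is infinitesimal. By (15), it equals the nonzero real number $-\psi([X])$. This contradiction proves Theorem C. ∎

## References

[A] J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971).

[B] M. Boshernitzan, Hardy fields and existence of transexponential functions, *Aequationes Math.* 30 (1986).

[Co] A. Conversano, Nilpotent groups, o-minimal Euler characteristic, and linear algebraic groups, arXiv:1904.09738.

[DM] L. van den Dries and C. Miller, On the real exponential field with restricted analytic functions, *Israel J. Math.* 85 (1994).

[DMM] L. van den Dries, A. Macintyre and D. Marker, The elementary theory of restricted analytic fields with exponentiation, *Ann. of Math.* 140 (1994).

[DS] L. van den Dries and P. Speissegger, The real field with convergent generalized power series, *Trans. Amer. Math. Soc.* 350 (1998).

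[E] M. J. Edmundo, Solvable groups definable in o-minimal structures, arXiv:math/0012041.

[F] Y. Fu, Towards trans-exponential o-minimal expansion of $(\mathbb R,+,\cdot,0,1,<)$, arXiv:2604.03477.

[Ka] T. Kaiser, Logarithms, constructible functions and integration on non-archimedean models of the theory of the real field with restricted analytic functions with value group of finite archimedean rank, arXiv:1803.00598.

[Kn] H. Kneser, Reelle analytische Lösungen der Gleichung $\varphi(\varphi(x))=e^x$ und verwandter Funktionalgleichungen, *J. Reine Angew. Math.* 187 (1950).

[LMS] J.-M. Lion, C. Miller and P. Speissegger, Differential equations over polynomially bounded o-minimal structures, *Proc. Amer. Math. Soc.* 131 (2003).

[MM] D. Marker and C. Miller, Levelled o-minimal structures, *Rev. Mat. Univ. Complut. Madrid* 10 (1997).

[MS] C. Miller and S. Starchenko, A growth dichotomy for o-minimal expansions of ordered groups, *Trans. Amer. Math. Soc.* 350 (1998).

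[O] A. Onshuus, Continuous isomorphisms between groups definable in o-minimal expansions of the real field, arXiv:2302.04251.

[P] A. Padgett, Sublogarithmic-transexponential series, arXiv:2211.06736.

[PSta] Y. Peterzil and S. Starchenko, On torsion-free groups in o-minimal structures, *Illinois J. Math.* 49 (2005).

[PSte] Y. Peterzil and C. Steinhorn, Definable compactness and definable subgroups of o-minimal groups, *J. London Math. Soc.* 59 (1999).

[S] P. Speissegger, The Pfaffian closure of an o-minimal structure, *J. Reine Angew. Math.* 508 (1999).

[W1] A. J. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, *J. Amer. Math. Soc.* 9 (1996).

[W2] A. J. Wilkie, A theorem of the complement and some new o-minimal structures, *Selecta Math.* 5 (1999).
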